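# Mergelyan's theorem and Kohn's conjecture on weakly pseudoconvex domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Mergelyan's uniform approximation theorem on every smoothly bounded pseudoconvex domain of finite type in $\mathbb C^n$, although sup-norm estimates for $\bar\partial$ can fail there. On every smoothly bounded pseudoconvex domain in $\mathbb C^2$, we prove that $A^\infty(D)$ is dense in $A(D)$. The main algebraic step also proves Kohn's conjecture that his multiplier algorithm terminates at smooth pseudoconvex points of finite type. Finally, we solve $\bar\partial$ in $W^k(D)$ and in $C^\infty(\overline D)$ on all bounded Lipschitz pseudoconvex domains.

## 1. Background and results

Let $D\Subset\mathbb C^n$, $n\ge2$. Put $A^r(D)=\mathcal O(D)\cap C^r(\overline D)$ and $A(D)=A^0(D)$. The domain has the *Mergelyan property* if $\mathcal O(\overline D)$ is dense in $A(D)$. Laurent-Thiébaut and Shaw [LS] studied the $C^\infty$ and $L^2$ analogues through Dolbeault cohomology.

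For uniform approximation, the main known results are as follows (see [FFW]).

- Henkin, Kerzman and Lieb proved the property for strongly pseudoconvex domains. It fails on the Diederich–Fornæss worm domain.
- Fornæss and Nagel [FN] proved it when a transverse holomorphic vector field exists near all weakly pseudoconvex points, and for real-analytic pseudoconvex domains in $\mathbb C^2$. See also [BR].
- Cho [Ch] proved it for finite type domains *that admit sup-norm estimates for $\bar\partial$*, such as those in $\mathbb C^2$.

Du [Du] recently showed that sup-norm estimates fail on some real-analytic pseudoconvex domains in every dimension $n\ge3$. So that route cannot give the general finite type case.

**Theorem A.** *Let $D\Subset\mathbb C^n$ be a smooth pseudoconvex domain of finite D'Angelo type. Then $\mathcal O(\overline D)$ is dense in $A^r(D)$ for every integer $r\ge0$. In particular, every bounded pseudoconvex domain with smooth real-analytic boundary has the Mergelyan property.*

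**Theorem B.** *Let $D=\{\rho<0\}\Subset\mathbb C^n$ be smooth and pseudoconvex. Assume that either*

*(a) $n=2$, or*

*(b) near the set of points of infinite type there is a holomorphic vector field $V$ with $\operatorname{Re}V\rho>0$.*

*Then $A^\infty(D)$ is dense in $A^r(D)$ for every integer $r\ge0$.*

Thus, for smooth pseudoconvex domains in $\mathbb C^2$, the $C^\infty$-Mergelyan property of [LS] implies the uniform one.

Call an ideal $I$ of germs of smooth complex functions *real radical* if $f\in I$ and $|g|^k\le|f|$ imply $g\in I$. Such an ideal is closed under conjugation. The union of Kohn's multiplier ideals $I^q_1\subset I^q_2\subset\cdots$ at a boundary point [K2] is the smallest real radical ideal $I^q$ containing $\rho$ and the coefficients of
$$\partial f_1\wedge\dots\wedge\partial f_j\wedge\partial\rho\wedge\bar\partial\rho\wedge(\partial\bar\partial\rho)^{n-q-j}\qquad(0\le j\le n-q,\ f_i\in I^q).\tag{1.1}$$

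**Theorem C (Kohn's conjecture).** *Let $1\le q\le n-1$. At a point of finite D'Angelo $q$-type of a smooth pseudoconvex hypersurface, $1\in I^q_k$ for some $k$.*

The real-analytic case is due to Kohn [K2] and Diederich–Fornæss [DF]; for Denjoy–Carleman classes see [N1]. The survey [N2] lists the smooth case as open. Together with [K2], Theorem C gives a new proof of Catlin's subelliptic estimates [C2], without a bound on the gain.

**Theorem D.** *Let $D\Subset\mathbb C^n$ be pseudoconvex with Lipschitz boundary, and let $k\ge0$ be an integer.*

*(i) For $q\ge1$, every $\bar\partial$-closed $(0,q)$-form in $W^k(D)$ is $\bar\partial$ of a form in $W^k(D)$. The same holds in $C^\infty(\overline D)$.*

*(ii) For $q\ge0$, the closed forms in $C^\infty(\overline D)$ are dense among the closed forms in $W^k(D)$.*

For smooth boundaries see Kohn [K1] and Catlin [C1]. The case $k=1$ of (i) was known for $C^2$ boundaries [H] and for certain products and intersections [CLS]. For Lipschitz boundaries it is Shaw's Problem 3 in [Sh]. For domains in $\mathbb C^n$, Theorem D removes the smoothness hypothesis from [LS, Corollary 2.5].

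We do not decide whether Theorem B holds for all smooth pseudoconvex domains when $n\ge3$.

**Method.** Negative powers $V^{-t}$ of a transverse holomorphic vector field regularize holomorphic functions. We replace $V$ by a nonlinear symbol that is holomorphic only to high order along the conormal bundle of $bD$. Sections 2–5 construct this symbol, and Section 6 uses it. Section 7 is independent of the rest.

## 2. Analytic discs from real radical ideals

Let $R$ be the ring of smooth complex germs at $0\in\mathbb C^m$. Call an ideal $I$ *$q$-closed* if it is real radical and contains the coefficients of $\bar\partial F_0\wedge\dots\wedge\bar\partial F_{m-q}$ whenever all $F_j\in I$.

**Proposition 2.1.** *Let $I\ne R$ be $q$-closed, $G\in I$ and $N\ge1$, and let $w:\mathbb C^m\to\mathbb C^{q-1}$ be linear. There are holomorphic polynomial maps of bounded degree*
$$\Gamma_i(\tau)=p_i+v_i\tau+o(|v_i|)\quad(|\tau|\le1),\qquad p_i\to0,\quad 0\ne v_i\to0,$$
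*such that each $w\circ\Gamma_i$ is constant and $G\circ\Gamma_i=O(|v_i|^N)$ on $|\tau|=1$.*

*Proof.* **Step 1: a minimal prime.** Let $\mathfrak p$ be a prime minimal over $I$. The ring $(R/I)_{\mathfrak p}$ is reduced and has only one prime, so it is a field. Hence, for finitely many $F_j\in\mathfrak p$, there is $s\notin\mathfrak p$ with all $sF_j\in I$.

If $|g|^k\le|F_0|$, then $|sg|^k\le|s^kF_0|$. So $sg\in I$, and $g\in\mathfrak p$. Also $\bar\partial(sF_j)\equiv s\,\bar\partial F_j$ modulo $\mathfrak p$. It follows that $\mathfrak p$ is itself $q$-closed.

Let $\kappa$ be the fraction field of $R/\mathfrak p$, with the induced conjugation. Write $[f]$ for the class of $f$.

**Step 2: a formal parametrization.** Let $x_1,\dots,x_{2m}$ be the real coordinates. Let $\mathcal T$ be the $\kappa$-vector space of derivations $X$ of $\kappa$ that annihilate $w$ and $\bar w$ and satisfy
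$$X[f]=\sum_j[\partial f/\partial x_j]\,Xx_j\qquad(f\in R).$$
A vector $(Xx_j)\in\kappa^{2m}$ defines a derivation by this formula exactly when the right side vanishes for all $f\in\mathfrak p$. The space $\mathcal T$ is closed under brackets and conjugation.

The vectors $[\bar\partial f]$, $f\in\mathfrak p$, span a space of dimension at most $m-q$, and $X\bar w=0$ imposes at most $q-1$ further conditions. So some nonzero $X\in\mathcal T$ annihilates all the holomorphic coordinates $z_j$.

After reordering the $x_j$, choose a basis $X_1,\dots,X_d$ of $\mathcal T$ with $X_ix_j=\delta_{ij}$ for $j\le d$. An element of $\mathcal T$ is determined by its values on $x_1,\dots,x_d$. Hence the $X_i$ are real and commute. Define a ring homomorphism
$$E:\kappa\to\kappa[[\xi_1,\dots,\xi_d]],\qquad Eg=\sum_a (X^ag)\,\xi^a/a!.$$
Then
$$E[f]=\sum_a\frac{[\partial_x^af]}{a!}(Ex-x)^a.\tag{2.1}$$
Indeed, either side $\Phi(f)$ has constant term $[f]$ and satisfies $\partial_{\xi_i}\Phi(f)=\sum_j\Phi(\partial_{x_j}f)\,\partial_{\xi_i}Ex_j$. Induction on the degree gives (2.1).

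Put $Z=Ez-z\in\kappa[[\xi]]^m$. Its Jacobian matrix is $(E X_iz_j)$. So its generic rank equals its rank $e$ at $\xi=0$, and $e<d$. Let $Z'$ consist of $e$ components with independent differentials at $0$, and complete $Z'$ to a formal coordinate system. By the rank condition, every component of $Z$ is a formal power series in $Z'$ alone.

**Step 3: a formal Bishop disc.** Extend conjugation to $\kappa[\tau,\tau^{-1}][[r]]$ by $\bar\tau=\tau^{-1}$ and $\bar r=r$. Choose $0\ne v\in\ker dZ(0)$. Then $dZ(0)\bar v\ne0$, since otherwise $\sum v_iX_i$ would annihilate both $z$ and $\bar z$.

We construct a real series $\xi=\sum_{k\ge1}r^k\xi^{(k)}(\tau)$ such that $Z'(\xi)$ contains no negative powers of $\tau$. Start with $\xi^{(1)}=\bar v\tau+v\tau^{-1}$. The coefficient of $r^k$ in $Z'(\xi)$ is $dZ'(0)\xi^{(k)}$ plus an already known Laurent polynomial. Since $dZ'(0)$ is onto, a suitable finite sum $\xi^{(k)}=\sum_{j>0}(u_j\tau^{-j}+\bar u_j\tau^j)$ cancels the negative powers.

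By Step 2, all of $\gamma=Z(\xi)=\sum_{k\ge1} r^k\gamma_k(\tau)$ then has polynomial coefficients $\gamma_k$. Moreover $w(\gamma)=0$, and $\gamma_1=c\tau$ with $c\ne0$. Since $[G]=0$, (2.1) gives
$$\sum_{a,b}\frac{[\partial^a\bar\partial^bG]}{a!\,b!}\gamma^a\bar\gamma^b=0.\tag{2.2}$$

**Step 4: actual discs.** Put $K=2N$. Replacing $r$ by $s\bar sr$ for a common denominator $s$, we may assume that $\gamma_1,\dots,\gamma_K$ have coefficients in $R/\mathfrak p$. Lift these coefficients to smooth germs with values in $\ker w$, keeping $\gamma_1=c\tau$. Set
$$\Gamma_{p,r}(\tau)=p+\sum_{k=1}^Kr^k\gamma_k(p,\tau).$$
On $|\tau|=1$, expand $G\circ\Gamma_{p,r}$ in $r$ to order $K$. By (2.2), the coefficient of each $r^k\tau^j$ is a function of $p$ belonging to $\mathfrak p$. Let $g\in\mathfrak p$ be the sum of their squared moduli. Then
$$|G\circ\Gamma_{p,r}|\le C\big(g(p)^{1/2}+r^{K+1}\big)\qquad(|\tau|=1).$$

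Some component of $c$ is not in the real radical ideal $\mathfrak p$. So no inequality $|c|^{2K+2}\le Cg$ holds near $0$. Choose $p_i\to0$ with $g(p_i)<(|c(p_i)|/i)^{2K+2}$, and put $r_i=|c(p_i)|/i$ and $v_i=r_ic(p_i)$. Then $|v_i|=ir_i^2$, so the maps $\Gamma_{p_i,r_i}$ have the required properties. ∎

## 3. Finite type and Kohn's conjecture

Near a pseudoconvex boundary point $0$, choose unitary coordinates and a defining function
$$\varrho=\operatorname{Re}z_n+\varphi(z_1,\dots,z_{n-1},\operatorname{Im}z_n),\qquad d\varphi(0)=0.$$
All level sets of $\varrho$ are translates of the boundary, hence pseudoconvex. Splitting a vector $v$ into a complex tangent vector and a multiple of $\partial/\partial z_n$ gives
$$\partial\bar\partial\varrho(v,\bar v)\ge-C|v|\,|\partial\varrho(v)|.\tag{3.1}$$
Put $\sigma_j=\varrho_{z_j}/\varrho_{z_n}$ and $m=2n-1$. Use coordinates $(z,\zeta_1,\dots,\zeta_{n-1})$ on $\mathbb C^m$, and set $\zeta_n=1$.

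**Proposition 3.1.** *If the D'Angelo $q$-type at $0$ is finite, then every $q$-closed ideal containing $\varrho$ and all $\zeta_j-\sigma_j$ contains $1$.*

The use of attached discs and a Hopf lemma is suggested by [BF]. Step 2 adapts D'Angelo's holomorphic decomposition [DA]; compare [E].

*Proof.* By the definition of finite $q$-type, there are a surjective linear map $w:\mathbb C^n\to\mathbb C^{q-1}$ and an integer $T\ge1$ such that
$$\operatorname{ord}(\varrho\circ c)\le T\operatorname{ord}c\tag{3.2}$$
for all nonconstant holomorphic germs $c:(\mathbb C,0)\to(\ker w,0)$. Put $N=2T^n+1$.

Suppose the ideal is proper. Apply Proposition 2.1 to $G=\varrho^2+|\zeta-\sigma|^2$ with exponent $2N$. Suppress the index $i$, and write $\Gamma=(\phi,\zeta)$ and $\epsilon=|v_i|$. Then $w\circ\phi$ is constant, and
$$\varrho\circ\phi=O(\epsilon^N),\qquad\zeta=\sigma\circ\phi+O(\epsilon^N)\qquad\text{on }|\tau|=1.\tag{3.3}$$
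The second relation shows that $\operatorname{diam}\phi(\overline{\mathbb D})\ge c_0\epsilon$ for some $c_0>0$. We will contradict this.

**Step 1: the whole disc is close to the boundary.** Let $u=\varrho\circ\phi$. By (3.1), $u_{\tau\bar\tau}\ge-C\epsilon|u_\tau|$. On the circle,
$$u_\tau/\varrho_{z_n}(\phi)=\zeta\cdot\phi'+O(\epsilon^N).$$
Now $\oint\zeta\cdot\phi'\,d\tau=0$ and $\varrho_{z_n}(\phi)\to1/2$. Stokes' theorem therefore gives
$$\Big|\int_{\mathbb D}u_{\tau\bar\tau}\Big|\le o(1)\|u\|_{C^1}+O(\epsilon^N).$$
By the lower bound on $u_{\tau\bar\tau}$, the same estimate holds for $\|u_{\tau\bar\tau}\|_{L^1}$.

Let $Q$ be the Taylor polynomial of $\varrho$ of degree $N-1$ at $\phi(0)$, composed with $\phi$. It has bounded degree in $\tau,\bar\tau$, and $\|u-Q\|_{C^2}=O(\epsilon^N)$. Equivalence of norms in finite dimension gives
$$\|Q\|_{C^1}\le C\Big(\|Q_{\tau\bar\tau}\|_{L^1}+\sup_{|\tau|=1}|Q|\Big)\le o(1)\|Q\|_{C^1}+O(\epsilon^N).$$
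So all coefficients of $Q$ are $O(\epsilon^N)$.

**Step 2: such discs are too small.** Write the Taylor polynomial of $\varrho$ at $p$, in the variable $y=z-p$, as
$$\varrho(p)+2\operatorname{Re}h_p(y)+|f_p(y)|^2-|g_p(y)|^2.$$
Here $h_p,f_p,g_p$ are holomorphic polynomial maps that vanish at $0$ and depend continuously on $p$. Explicitly, if the mixed terms are $\operatorname{Re}\sum_bB_b(y)\bar y^b$, then $f_p$ and $g_p$ have components $(B_b\pm y^b)/2$.

Take $p=\phi(0)$ and $y(\tau)=\phi(\tau)-p$. The pure terms of $Q$ give $h_p(y(\tau))=O(\epsilon^N)$. The mixed terms show that the Gram matrices of the coefficient vectors of $f_p(y(\tau))$ and $g_p(y(\tau))$ differ by $O(\epsilon^N)$. Their square roots then differ by $O(\epsilon^{N/2})$. After padding $f_p,g_p$ with zeros, polar decomposition gives a unitary matrix $U$ such that
$$H_i:=(w,\ h_p,\ f_p-Ug_p)\quad\text{satisfies}\quad H_i(y(\tau))=O(\epsilon^{N/2})\ \text{ on }\overline{\mathbb D}.$$

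Pass to a subsequence with $H_i\to H$. Then $|\varrho(y)|\le C(|H(y)|+|y|^N)$. If a curve $c$ had $\operatorname{ord}(H\circ c)>T\operatorname{ord}c$, its projection to $\ker w$ would violate (3.2). So $\operatorname{ord}(H\circ c)\le T\operatorname{ord}c$ for all curves through $0$. By [DA, Theorem 2.7], this implies
$$\mu:=\dim\mathcal O_0/(H)\le T^n.$$

Let $H_a$ denote the polynomial map with coefficient vector $a$, for $a$ near the coefficient vector of $H$. By the preparation theorem, $\mathcal O_{y,a}/(H_a(y))$ is generated by $\mu$ elements over $\mathcal O_a$. By Cayley–Hamilton, the ideal $(H_a(y))$ contains, for each $j$, a monic polynomial $P_j(a,y_j)$ of degree $\mu$ in $y_j$.

Hence $y_j(\tau)$ stays within $O(\epsilon^{N/(2\mu)})$ of a set of at most $\mu$ points. By connectedness, $\operatorname{diam}\phi(\overline{\mathbb D})=O(\epsilon^{N/(2\mu)})=o(\epsilon)$, a contradiction. ∎

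**Proof of Theorem C.** Let $I=\{F\in R: F(z,\sigma(z))\in I^q\}$. This ideal is real radical and contains $\varrho$ and $\zeta_j-\sigma_j$. By Proposition 3.1 it suffices to show that it is $q$-closed.

Put $L_k=\partial_{z_k}-\sigma_k\partial_{z_n}$ for $k<n$. The Levi matrix is $\partial\bar\partial\varrho(L_j,\bar L_k)=\varrho_{z_n}\bar L_k\sigma_j$. So the conjugate of (1.1) says that $I^q$ contains all $(n-q)$-minors formed from rows $(\bar L_kf)_k$, $f\in I^q$, and rows $(\bar L_k\sigma_j)_k$.

Let $F\in I$ and $f=F(z,\sigma(z))$. Along $\zeta=\sigma(z)$, the form $\bar\partial F$ is a smooth combination of $\bar\partial f$, the forms $\bar\partial\sigma_j$, and the $n-1$ forms $\bar\partial(\bar\zeta_j-\bar\sigma_j)$. A nonzero wedge product of $m-q+1=2n-q$ such forms has at least $n-q+1$ factors of the first two kinds. Expand these in the frame $\bar L_1,\dots,\bar L_{n-1},\partial_{\bar z_n}$. Every coefficient is then a combination of the minors above, so it lies in $I^q$. ∎

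## 4. An almost holomorphic symbol

In Sections 4–6, $D$ is smooth, bounded and pseudoconvex. Let $\rho$ be the signed distance to $bD$, and let $\nu=2\,\partial\rho/\partial\bar z$ be the outward unit normal, defined near $bD$. Put
$$\Sigma=\{(z,[\bar\nu(z)]):z\in bD\}\subset\mathbb C^n\times\mathbb P^{n-1},\qquad\theta=\sum_j\nu_j(z)\zeta_j,\qquad\alpha=\frac{\bar\partial\theta}{\theta}.$$
Then $\alpha$ is a well-defined $\bar\partial$-closed form near $\Sigma$. In the coordinates of Section 3, $\Sigma=\{\varrho=0,\ \zeta=\sigma\}$. Let $G_0=\operatorname{dist}(\cdot,\Sigma)^2$.

All functions in this section are germs along $\Sigma$. For smooth $G\ge0$, say that $\alpha$ is *exact modulo $G$* if for every $N$ there is $h\in C^{N+1}$ with $|\alpha-\bar\partial h|\le CG^N$.

**Proposition 4.1.** *Under either hypothesis of Theorem B, $\alpha$ is exact modulo $G_0$.*

We use the following fact. If $g\ge0$ is Lipschitz, $\beta\in C^M$ and $|\beta|\le Cg^M$, then
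$$|\nabla^j\beta|\le C'g^{M-j}\qquad(j\le M).\tag{4.1}$$
It follows by interpolation on balls of radius comparable to $g$.

**Lemma 4.2.** *Let $F=(F_1,\dots,F_m)$ be smooth with $|F|^k\le CG$ for some $k$. Put $J_F=|\bar\partial F_1\wedge\dots\wedge\bar\partial F_m|^2$. If $\alpha$ is exact modulo $G+J_F$, then it is exact modulo $G$.*

*Proof.* Write $J=J_F$ and fix $N$. For a large $M$, choose $h\in C^{M+1}$ with $\beta:=\alpha-\bar\partial h=O((G+J)^M)$.

On $\{J>0\}$, define $(0,1)$ vector fields $W_j$ by $W_jF_l=\delta_{jl}$. They commute, and each derivative of their coefficients is bounded by a power of $1/J$. Since $\bar\partial\beta=0$, the function $\beta_\gamma=W^{\gamma-e_j}\beta(W_j)$ does not depend on the choice of $j$ with $\gamma_j>0$. Put
$$u=-\sum_{1\le|\gamma|\le kN}\frac{(-F)^\gamma}{\gamma!}\beta_\gamma.$$
Differentiating gives a telescoping sum, and
$$(\beta-\bar\partial u)(W_j)=\sum_{|\gamma|=kN}\frac{(-F)^\gamma}{\gamma!}\beta_{\gamma+e_j}.\tag{4.2}$$

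Let $\chi$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put $v=\chi(G/J)u$. By (4.1), on $\{G\le2J,\ J>0\}$ all the $\beta_\gamma$ above, and all derivatives of $v$ of order at most $N+2$, are $O(J^{M-C_1})$. Here $C_1$ is independent of $M$. So for large $M$, the function $v$ extends by zero across $\{J=0\}$ to a $C^{N+1}$ function.

Where $G<J$, (4.2) gives $\beta-\bar\partial v=O(|F|^{kN})=O(G^N)$. Where $G\ge J$, both $\beta$ and $\bar\partial v$ are $O(G^N)$. ∎

**Proof of Proposition 4.1 in case (b).** Let $\mathcal G$ consist of all functions obtained from $G_0$ by finitely many steps $G\mapsto G+J_F$ as in Lemma 4.2. A step remains admissible when $G$ increases, so $\mathcal G$ is directed upward.

Fix $p\in\Sigma$ over a point of finite type. The germs $f$ at $p$ with $|f|^k\le CG$ for some $k$ and some $G\in\mathcal G$ form a real radical ideal. It contains $\varrho$ and $\zeta-\sigma$. It is $1$-closed, since germs in it can be multiplied by a cutoff and then used in a step. By Proposition 3.1, some $G\in\mathcal G$ is positive at $p$.

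Near the points of $\Sigma$ over points of infinite type, $V\cdot\zeta/\theta$ has positive real part. There $h=-\log(V\cdot\zeta/\theta)$ solves $\bar\partial h=\alpha$. By compactness, some $G\in\mathcal G$ has all its zeros in this open set. Cutting off $h$ shows that $\alpha$ is exact modulo $G$. Now apply Lemma 4.2 finitely many times. ∎

## 5. Arbitrary smooth pseudoconvex domains in $\mathbb C^2$

Put $L=\bar\nu_2\partial_{z_1}-\bar\nu_1\partial_{z_2}$ and $Z=2\sum\nu_j\partial_{z_j}$, so that $L\rho=0$ and $Z\rho=1$. Write $Z-\bar Z=iT$, where $T$ is a real tangent field. Let $\lambda=\partial\bar\partial\rho(L,\bar L)\ge0$ on $bD$.

**Lemma 5.1.** *Let $B$ be a smooth square matrix and $g$ a smooth vector on $bD$. For all $N$ and $M$ there is $u\in C^M(bD)$ with $|(\bar L+B)u-g|\le C\lambda^N$.*

*Proof.* We use Kohn's weight. Put $P=e^{t|z|^2}\bar Le^{-t|z|^2}$, $A=\lambda T$ and $K=2N$.

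Since $\bar LL\rho=0$, applying $\bar L$ to the coefficients of $L$ gives a field of the form $aL-\lambda Z$. Therefore
$$[L,\bar L]=\bar a\bar L-aL+iA,\qquad\bar LL|z|^2=1+aL|z|^2-\lambda Z|z|^2.$$
For the adjoint $P^*$ in $L^2(bD)$, it follows that
$$[P^*,P]=2t-\bar aP-aP^*-iA+t\lambda b_1+b_2,$$
where $b_1,b_2$ are smooth and independent of $t$. Use $\|Pf\|^2=\|P^*f\|^2+\langle[P^*,P]f,f\rangle$ and $\lambda\le\varepsilon+C_\varepsilon\lambda^K$. For smooth $f$ and large $t$ we get
$$\sqrt t\,\|f\|\le C\big(\|Pf\|+\|Af\|+\sqrt t\,\|\lambda^Kf\|\big).\tag{5.1}$$

Fix a positive integer $s$. Let $\Lambda=(t^2-\Delta_{bD})^{-s}$ and $\|f\|_*=\|\Lambda f\|$. For a differential operator $Q$ of order $j\le2s$, we have $\|\Lambda Q\|\le Ct^{j-2s}$. Expanding $[W,\Lambda]=\Lambda[\Lambda^{-1},W]\Lambda$ therefore gives
$$\|[W,\Lambda]f\|\le C\|f\|_*,\qquad\|[b,\Lambda]f\|\le Ct^{-1}\|f\|_*$$
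for a vector field $W$ and a function $b$, uniformly in $t\ge1$. Applying (5.1) to $\Lambda f$ shows that (5.1) also holds in the norm $\|\cdot\|_*$ for large $t$.

In this norm, $A$ is skew-symmetric up to a uniformly bounded operator. So the numbers $x_j=\|A^jf\|_*$ satisfy $x_j^2\le x_{j-1}(x_{j+1}+Cx_j)$. By induction $x_j\le\varepsilon x_{j+1}+C_\varepsilon x_0$, and hence $x_1\le x_K+Cx_0$, with $C$ independent of $t$.

For any fixed smooth matrix $B'$ and one sufficiently large $t$, we conclude that
$$\|f\|_{H^{-2s}}\le C\big(\|(P+B')f\|_{H^{-2s}}+\|A^Kf\|_{H^{-2s}}+\|\lambda^Kf\|_{H^{-2s}}\big).$$
Choose $B'$ so that $-(P+B')$ is the transpose of $e^{-t|z|^2}(\bar L+B)e^{t|z|^2}$. By Hahn–Banach there are $u,v_1,v_2\in H^{2s}$ with
$$g=(\bar L+B)u+e^{t|z|^2}\big((A^{\mathsf t})^Kv_1+\lambda^Kv_2\big).$$
For large $s$ these functions are of class $C^{M+K}$.

Each term of $(A^{\mathsf t})^Kv_1$ contains a product $T^{j_1}\lambda\cdots T^{j_K}\lambda$ with $\sum j_i\le K$. Since $\lambda\ge0$, we have $|T\lambda|\le C\sqrt\lambda$, so $|T^j\lambda|\le C\lambda^{(1-j/2)_+}$. Each such product is therefore $O(\lambda^{K/2})=O(\lambda^N)$. ∎

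**Proof of Proposition 4.1 in case (a).** Extend $\lambda$ to be constant along normals. The function $\eta=(\bar\nu_2\zeta_1-\bar\nu_1\zeta_2)/\theta$ is a holomorphic coordinate on each fibre, and $\Sigma=\{\rho=\eta=0\}$. Let $\bar L$ and $\bar Z$ act with $\zeta$ fixed. Then $\bar L\eta$ and $\alpha(\bar L)$ are polynomials in $\eta$ with smooth coefficients, and $\bar L\eta=-2\lambda$ on $\Sigma$.

Take $h=\sum_{j<N}h_j(z)\eta^j$. The first $N$ coefficients in $\eta$ of $\bar Lh-\alpha(\bar L)$ form a vector $(\bar L+B)(h_j)-g$. By Lemma 5.1 we can choose $h$, as differentiable as we wish, so that $\beta=\alpha-\bar\partial h$ satisfies
$$\beta(\bar L)=O\big((\lambda+|\eta|)^N\big)\quad\text{on }\{\rho=0\}.\tag{5.2}$$

Add $-\sum_{j=1}^N\frac{(-\rho)^j}{j!}\bar Z^{j-1}\beta(\bar Z)$ to $h$. This preserves (5.2) and holomorphy in $\zeta$, and it makes the new $\beta(\bar Z)$ divisible by $\rho^N$.

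Since $\bar\partial\beta=0$, the function $b=\beta(\bar L)$ satisfies an equation $\bar Zb=c\,b+\rho^Nc'$. So for $j<N$, its $j$-th normal derivative on $\{\rho=0\}$ is a tangential operator of order $j$ applied to $b$. By (5.2), (4.1) and Taylor's formula,
$$\beta=O\big((|\rho|+|\eta|+\lambda)^N\big).$$

Finally let $F=(\rho,\eta,\bar\eta)$, so that $|F|^2\le CG_0$. On $\Sigma$, the form $\bar\partial\rho\wedge\bar\partial\eta\wedge\bar\partial\bar\eta$ takes the value $-2\lambda$ on $(\bar Z,\bar L,\partial_{\bar\eta})$. Hence $\lambda^2\le C(G_0+J_F)$. So $\alpha$ is exact modulo $G_0+J_F$, and Lemma 4.2 applies. ∎

## 6. Proofs of Theorems B and A

Fix $f\in A^r(D)$ and an integer $k>n+r$, so that $W^k(D)\subset C^r(\overline D)$. Put $N=2k+2$. We work in a collar $0<\delta<\delta_0$, where $\delta=-\rho(z)$ and $\delta_0$ is small.

**Fractional integrals.** Let $p(z,\zeta)$ be a homogeneous polynomial of degree $d$ in $\zeta$. For $\operatorname{Re}t>0$ put
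$$I_t[p](z)=\frac1{\Gamma(t+d)}\int_0^{\delta_0}s^{t+d-1}\big(p(z,\partial)f\big)(z-s\nu(z))\,ds,$$
with the coefficients of $p$ frozen at $z$.

Write $\equiv$ for equality modulo finite sums of terms $a(z,t)(\partial^\gamma f)(z-\delta_0\nu(z))$, where $a$ is entire in $t$ and highly differentiable in $z$. Such terms are bounded in $C^{k+1}$, locally uniformly in $t\in\mathbb C$. Integration by parts in $s$ gives the first formula below, and the chain rule then gives the second:
$$I_t[\theta p]\equiv I_t[p],\qquad\partial_{\bar z_j}I_t[p]\equiv I_t\big[\theta\,p_{\bar z_j}-(t+d)\,\theta_{\bar z_j}p\big].\tag{6.1}$$

Put $\ell=\zeta-\theta\bar\nu$. Each $\ell_j(z,\partial)$ is a complex tangential derivative. The domain contains a polydisc about $z-s\nu$ with normal radius $c(\delta+s)$ and tangential radii $c\sqrt{\delta+s}$. Cauchy's estimates give
$$\big|\nabla_z^j\big[(\ell^\gamma(z,\partial)f)(z-s\nu)\big]\big|\le C(\delta+s)^{-|\gamma|/2-(j-r)_+}.$$
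Integrating in $s$ yields three facts.

1. $I_t[\ell^\gamma]$ is $C^r$ up to $bD$, and is holomorphic in $t$ with values in $C^r$. It is $C^k$ up to $bD$ when $\operatorname{Re}t>k$.
2. As $t\downarrow0$, $I_t[1]\to f$ in $C^r$, while $I_t[\ell^\gamma]$ stays bounded in $C^r$ for $\gamma\ne0$.
3. Uniformly for $t\in(0,1]$, and on compact subsets of $\operatorname{Re}t>0$,
$$|\nabla^jI_t[\ell^\gamma]|\le C\big(1+\delta^{|\gamma|/2-1-j}\big).\tag{6.2}$$

**The regularization.** By Proposition 4.1, choose $h\in C^{M+1}$ with $\alpha-\bar\partial h=O(G_0^M)$, where $M$ is much larger than $N$. View $h$ as homogeneous of degree $0$ in $\zeta$. Put
$$b_\gamma(z,t)=\frac{(\partial_\zeta^\gamma e^{th})(z,\bar\nu(z))}{\gamma!},\qquad P=\sum_{|\gamma|\le N}b_\gamma\,(\ell/\theta)^\gamma,\qquad S_t=\sum_{|\gamma|\le N}b_\gamma I_t[\ell^\gamma].$$
At $t=0$ we have $b_0=1$, and all other $b_\gamma$ vanish. So $S_t\to f$ in $C^r$ as $t\downarrow0$.

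*Claim: $\bar\partial S_t$ has bounded derivatives up to order $k$, with the same uniformity in $t$ as in (6.2).*

Since $\zeta/\theta=\bar\nu+\ell/\theta$, the function $P$ is the holomorphic part of the Taylor polynomial of $e^{th}$ in the fibre. The coefficients of the other terms vanish to high order on $bD$, because $\alpha$ has no $d\bar\zeta$ component. Hence $P-e^{th}$ vanishes to order $N+1$ on $\Sigma$. It follows that $\bar\partial P-tP\alpha$ vanishes to order $N$ there.

By (6.1), $S_t\equiv I_t[\theta^NP]$ and $\partial_{\bar z_j}S_t\equiv I_t[Q]$, where
$$Q=\theta^{N+1}\big(P_{\bar z_j}-tP\,\theta_{\bar z_j}/\theta\big)$$
is a homogeneous polynomial of degree $N+1$ in $\zeta$. Substituting $\zeta=\theta\bar\nu+\ell$ gives
$$Q=\sum_{|\gamma|\le N+1}c_\gamma\,\ell^\gamma\theta^{N+1-|\gamma|},\qquad c_\gamma=(\partial_\zeta^\gamma Q)(z,\bar\nu)/\gamma!.$$
So $\partial_{\bar z_j}S_t\equiv\sum c_\gamma I_t[\ell^\gamma]$.

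Since $Q$ vanishes to order $N$ on the cone over $\Sigma$, we have $|\nabla^ic_\gamma|\le C\min(1,\delta^{N-|\gamma|-i})$ for $i\le k$. If $|\gamma|\ge N$, the right side of (6.2) is already bounded for derivatives of order at most $k$. If $|\gamma|<N$, Leibniz' rule bounds such derivatives of $c_\gamma I_t[\ell^\gamma]$ by $C(1+\delta^{N-|\gamma|/2-1-k})\le C'$. This proves the claim.

**Proof of Theorem B.** Let $\psi$ be a cutoff supported in $\{\delta<\delta_0\}$ and equal to $1$ near $bD$. Put $g_t=f+\psi(S_t-f)$. This is a holomorphic family in $C^r(\overline D)$, and it tends to $f$ as $t\downarrow0$. By the claim, $\bar\partial g_t$ is locally bounded in $W^k$, hence holomorphic with values in $W^k$. It also tends weakly to $0$ in $W^k$ as $t\downarrow0$.

By Theorem D(i), there is a bounded linear solution operator $\mathcal K$ for $\bar\partial$ from closed $W^k$ forms to $W^k$. Then
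$$f_t=g_t-\mathcal K\bar\partial g_t\qquad(\operatorname{Re}t>0)$$
is a holomorphic family in $A^r(D)$ that tends weakly to $f$ as $t\downarrow0$. For $\operatorname{Re}t>k$ it lies in $W^k\cap\mathcal O(D)$, and hence in the closure of $A^\infty(D)$ by Theorem D(ii).

Let $\mu$ be a continuous functional on $C^r(\overline D)$ that annihilates $A^\infty(D)$. The holomorphic function $\mu(f_t)$ vanishes for $\operatorname{Re}t>k$, so it vanishes identically. Letting $t\downarrow0$ gives $\mu(f)=0$. The Hahn–Banach theorem finishes the proof. ∎

**Proof of Theorem A.** Hypothesis (b) is vacuous, so it suffices to approximate $f\in A^\infty(D)$. This step is classical. A finite type domain has a defining function $\rho'$ such that $D_\epsilon=\{\rho'<\epsilon\}$ is pseudoconvex for all small $\epsilon>0$. This goes back to Catlin and Sibony; see [Sa, Theorem 1].

Extend $f$ smoothly. On $D_\epsilon$, the form $\bar\partial f$ and its derivatives are $O(\epsilon^j)$ for every $j$. Hörmander's theorem gives solutions of $\bar\partial u_\epsilon=\bar\partial f$ with $\|u_\epsilon\|_{L^2(D_\epsilon)}=O(\epsilon^j)$ for every $j$. Interior estimates give $u_\epsilon\to0$ in $C^r(\overline D)$, and $f-u_\epsilon\in\mathcal O(D_\epsilon)$. ∎

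## 7. Proof of Theorem D

We solve locally with Calderón-type cone kernels. We then globalize using the action of the coordinate functions on cohomology, in the spirit of Laufer's arguments and of Taylor's joint spectrum. We need the following theorem [A, Shu]: *an entire family of surjective bounded operators between Hilbert spaces, parametrized by $\mathbb C^n$, has an entire family of right inverses.*

Solvability in $W^0=L^2$ is Hörmander's theorem. Assume solvability in $W^k$ in all degrees, with a bounded linear solution operator $\mathcal K$. For $\epsilon\in\{1,\frac12,\frac14,\dots\}$ put
$$\|f\|_\epsilon^2=\|f\|_{W^k}^2+\epsilon^2\|f\|_{W^{k+1}}^2.$$
Let $\mathcal C^q$ be the Hilbert space of sequences $f=(f_\epsilon)$ of $(0,q)$-forms with $\sum_\epsilon(\|f_\epsilon\|_\epsilon^2+\|\bar\partial f_\epsilon\|_\epsilon^2)<\infty$. Let $\mathcal Z^q$ be the subspace of $\bar\partial$-closed sequences. Smooth functions act boundedly on $\mathcal C^q$. We show that this complex is exact in degrees $q\ge1$.

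**Step 1.** *For $a\in\mathbb C^n$ and $f\in\mathcal Z^q$, there is $u\in\mathcal C^{q-1}$ such that $f-\bar\partial u$ vanishes near $a$.*

We may assume $a\in\overline D$. Choose a neighbourhood $U$ of $a$ and an open truncated cone $V$ with $(U\cap D)-V\subset D$. Take $\phi\in C_c^\infty(V)$ with integral $1$. Write $g^{(s)}=s^{-2n}g(\cdot/s)$, and put
$$K_j=\frac1\epsilon\int_0^\epsilon(x_j\phi)^{(s)}\,ds\qquad(1\le j\le2n).$$
Since $\partial_s\phi^{(s)}=-\sum\partial_{x_j}(x_j\phi)^{(s)}$, the Dirac mass equals $\phi^{(\epsilon)}+\epsilon\sum\partial_{x_j}K_j$. The kernels $\phi^{(\epsilon)}$ and $K_j$ are supported in $V\cup\{0\}$, and their Fourier transforms are $O((1+\epsilon|\xi|)^{-1})$.

Let $\mathcal E$ be a $W^k$ extension operator, and set
$$u_\epsilon=\phi^{(\epsilon)}*\mathcal E\mathcal Kf_\epsilon+\sum_jK_j*\mathcal E\mathcal K(\epsilon\,\partial_{x_j}f_\epsilon).$$
Then $\|u_\epsilon\|_\epsilon\le C\|f_\epsilon\|_\epsilon$, and $\bar\partial u_\epsilon=f_\epsilon$ on $U\cap D$. Multiply by a fixed cutoff supported in $U$ and equal to $1$ near $a$.

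We now argue by descending induction on $q\ge1$, assuming exactness in all degrees above $q$.

**Step 2.** *If $f\in\mathcal Z^q$ vanishes near $a$, then $f=\sum(z_j-a_j)g_j$ with $g_j\in\mathcal Z^q$.*

Let $\iota$ be contraction with $z-a$ on the Koszul complex $\Lambda^\bullet\mathbb C^n\otimes\mathcal C^\bullet$. It commutes with $\bar\partial$. We show that if $f$ has form degree at least $q$, vanishes near $a$, and satisfies $\iota f=\bar\partial f=0$, then $f=\iota g$ with $\bar\partial g=0$.

Use descending induction on the form degree. Wedging with $\overline{(z-a)}/|z-a|^2$ gives $f=\iota g'$ with $g'$ vanishing near $a$. The induction hypothesis applies to $\bar\partial g'$. Together with exactness above degree $q$, it gives $\bar\partial g'=\iota\bar\partial g''$. Take $g=g'-\iota g''$.

**Step 3.** By Steps 1 and 2, the operator
$$\mathcal C^{q-1}\oplus(\mathcal Z^q)^n\to\mathcal Z^q,\qquad(u,g)\mapsto\bar\partial u+\sum_j(z_j-a_j)g_j$$
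is onto for every $a\in\mathbb C^n$. Given $f\in\mathcal Z^q$, the quoted theorem provides entire functions $u(a)$ and $g_j(a)$ with
$$f=\bar\partial u(a)+\sum_j(z_j-a_j)g_j(a).$$
Substitute $a=z$, meaning the map $\sum a^\gamma c_\gamma\mapsto\sum z^\gamma c_\gamma$. The resulting series converge because multiplication by each $z_j$ is bounded. This map commutes with $\bar\partial$ and annihilates the last sum. So $f$ is exact, which completes the induction on $q$.

**Conclusion.** By the open mapping theorem, for each $\epsilon$, every closed $f\in W^{k+1}$ of positive degree has a solution with $\|u\|_\epsilon\le C\|f\|_\epsilon$. The constant is independent of $\epsilon$. Choosing $\epsilon$ small, depending on $f$, gives
$$\bar\partial u=f,\qquad u\in W^{k+1},\qquad\|u\|_{W^k}\le2C\|f\|_{W^k}.\tag{7.1}$$
This proves (i) for every finite $k$.

Now let $f\in W^k$ be closed, of any degree. Take a finite partition of unity $\chi_a$ subordinate to the neighbourhoods in Step 1, with corresponding mollifiers $\phi_a$. The smooth forms $f_s=\sum\chi_a(\phi_a^{(s)}*\mathcal Ef)$ tend to $f$ in $W^k(D)$, and
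$$\bar\partial f_s=\sum\bar\partial\chi_a\wedge(\phi_a^{(s)}*\mathcal Ef-f)\to0\quad\text{in }W^k(D).$$
Correcting $f_s$ by (7.1) shows that closed $W^{k+1}$ forms are dense among closed $W^k$ forms. Iterating with summable errors proves (ii).

Finally, let $f\in C^\infty(\overline D)$ be closed, of positive degree. By this density we can choose solutions $u_k\in W^k$ with $\|u_{k+1}-u_k\|_{W^k}\le2^{-k}$. They converge to a solution in $C^\infty(\overline D)$. ∎
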